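# Polynomial phases over primes in intervals of length $x^{11/19+\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate exponential sums of the von Mangoldt and Möbius functions with arbitrary polynomial phases in all intervals $(x,x+H]$ with $H\ge x^{11/19+\varepsilon}$. Here $11/19=0.5789\ldots$. The best previous exponent was $3/5$, with partial results at $0.58$ for linear phases. We deduce the asymptotic formula in the Waring–Goldbach and ternary Goldbach problems with almost equal primes in the same range.

## 1. Introduction

Let $x$ be a large integer, and put $I=(x,x+H]$, $T=x/H$ and $\mathcal L=\log x$. For a real polynomial $g$ of degree at most $k$, write
$$g(x+h)=\alpha_0+\alpha_1h+\dots+\alpha_kh^k,\qquad S_f(g)=\sum_{n\in I}f(n)e(g(n)).$$

### Previous results

Let $H=x^\theta$. Huang [Hu] obtained a power saving for $S_\Lambda(\alpha n^k)$ on minor arcs when $k\ge3$ and $\theta>3/4$. He applied it to the Waring–Goldbach problem with $\theta>19/24$.

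The conclusion of Theorem 1 below was previously known in the following ranges:

- $\theta>5/8$ for $k=1$, by Zhan [Z];
- $\theta>2/3$ for all $k$, by Matomäki and Shao [MS];
- $\theta>5/8$ for all $k$, by Matomäki, Shao, Tao and Teräväinen [MSTT];
- $\theta>3/5$ for all $k$, by Matomäki, Pandey, Pliego, Teräväinen and Wang [MPPTW, Corollary 1.3].

For $k=1$, Pliego and Wang [PW] reach $\theta>0.58$, but they must exclude the wider arcs $\|q\alpha\|\le x\mathcal L^{O(1)}/H^2$. On those arcs they save $\mathcal L^{1/3-\varepsilon}$ for $\mu$. Their result for $\Lambda$ there, and their application to the ternary Goldbach problem, assume an unproved fourth moment bound.

### New results

**Theorem 1.** Let $k\ge1$ and $\varepsilon,A>0$. Let $x^{11/19+\varepsilon}\le H\le x^{1-\varepsilon}$ with $x$ sufficiently large. Then $|S_\mu(g)|\le H\mathcal L^{-A}$. Also $|S_\Lambda(g)|\le H\mathcal L^{-A}$, unless there is a positive integer $q\le\mathcal L^{B}$ with
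$$\|q\alpha_j\|\le \mathcal L^{B}H^{-j}\qquad(1\le j\le k),$$
where $B=B(A,k,\varepsilon)$. For $g(n)=\alpha n^k$, the exceptional condition may be replaced by $\|q\alpha\|\le\mathcal L^Bx^{1-k}H^{-1}$.

We save a power of $x$ unless $e(g(n))$ resembles a periodic function times $n^{it}$. Put $\lambda_j(y)=(-1)^{j-1}/(2\pi jy^j)$.

**Theorem 2.** Given $k$ and $\varepsilon$, there is $C$ such that the following holds for every small $\rho>0$ and all large $x$. Let $x^{11/19+\varepsilon}\le H\le x^{2/3}$, let $f\in\{\Lambda,\mu\}$, and suppose $|S_f(g)|\ge Hx^{-\rho}$. Then there are a positive integer $q\le x^{C\rho}$ and a real $t$ with $|t|\le x^{C\rho}T^{k+1}$ such that
$$\|q(\alpha_j-t\lambda_j(x))\|\le x^{C\rho}H^{-j}\qquad(1\le j\le k).\tag{1.1}$$
For $g(n)=\alpha n^k$ we may also require $\|q\alpha\|\le x^{C\rho-k}T^{\min(3,k+1)}$.

For $k\ge3$ these last arcs are wider than Huang's by a factor $T$. Theorem 1 applies inside them.

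**Theorem 3.** Let $k\ge2$ and $s\ge k^2+k+3$, or let $k=1$ and $s\ge3$. Let $11/19<\theta<1$, $X=(n/s)^{1/k}$ and $H=X^\theta$. Then, for every $A$,
$$\sum_{\substack{p_1^k+\dots+p_s^k=n\\ |p_i-X|\le H}}\ \prod_{i=1}^s\log p_i=\mathfrak S(n)\mathfrak J(n)+O\big(H^{s-1}X^{1-k}(\log X)^{-A}\big).$$
Here $\mathfrak S(n)$ is the usual Waring–Goldbach singular series, and
$$\mathfrak J(n)=\int_{\mathbb R}\Big(\int_{X-H}^{X+H}e(\beta y^k)\,dy\Big)^se(-\beta n)\,d\beta\asymp H^{s-1}X^{1-k}.$$

What is new in Theorem 3 is the asymptotic formula. The existence of solutions is known in shorter intervals by transference. For example, Salmensuu [Sa] has $\theta>0.55$ for $k\ge4$ and $s>k^2+k$, and $\theta>0.525$ for large $s$.

### Method

Two configurations in Heath-Brown's identity stop earlier arguments at $3/5$; see the introductions of [PW] and [MPPTW].

The first has five factors of size $x^{1/5}$. We group them as $lmn$ and apply Weyl differencing along short lattice lines that are nearly tangent to the hyperbola $lm=x/n$. This gives an estimate with arbitrary coefficients (Section 5). Such lines were used in [MSTT] for two smooth variables. We also extend that estimate to three smooth variables (Section 4).

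The second has four factors of size $x^{1/4}$, twisted by $n^{it}$ with $t$ large. Here we expand a mean square and find cancellation along lattice lines in a thin sector (Lemma 10).

The proofs are unconditional. They do not use the recently announced zero-free half-plane [O].

## 2. Preliminaries

Theorem 1 is known for $H\ge x^{2/3}$ [MSTT, Corollary 1.3]. Until Section 8 we therefore assume
$$x^{1/3}\le T\le x^{8/19-\varepsilon}.$$
Fix $\eta>0$ sufficiently small in terms of $\varepsilon$, and put
$$Y=Tx^\eta\le x^{8/19},\qquad K=\lfloor x^{\eta/10}\rfloor .$$

Let $\rho$ be sufficiently small in terms of $k,\varepsilon,\eta$. We use the following conventions.

- $X\lesssim X'$ means $|X|\le x^{C\rho}X'$ for large $x$, with $C$ independent of $\rho$. In particular, logarithms and divisor functions are $\lesssim1$.
- A quantity is *power small* if it is $O(x^{-c})$ with $c>0$ independent of $\rho$.
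- In Sections 2–5, $q$ is a positive integer with $q\lesssim1$, which may be replaced by a multiple from line to line. If $q$ depends on a member of a family, we make it constant on a proportion $\gtrsim1$ of the family by pigeonholing.
- $I'$ denotes an interval $(x,x+H']$ with $H'\le H$.

### 2.1. Known exponential sum estimates

Let $p(t)=\sum p_jt^j$ have bounded degree, let $x^c\le Z\le x^{O(1)}$, and let $\Delta$ be power small. The following are forms of lemmas of Weyl and Vinogradov [GT, Proposition 4.3 and Lemma 4.5]; see also [MS, Lemmas 3.1 and 3.2].

**(W)** If $|\sum_{t\in J}e(p(t))|\gtrsim Z$ for an interval $J\subset[-O(Z),O(Z)]$, then $\|qp_j\|\lesssim Z^{-j}$ for $j\ge1$.

**(V)** If $\|p(t)\|\lesssim\Delta$ for $\gtrsim Z$ integers $t\ll Z$, then $\|qp_j\|\lesssim\Delta Z^{-j}$ for $j\ge1$.

The divisor bound and (V) give the following.

**(V′)** If $\|\gamma(t_1\cdots t_r)^j\|\lesssim\Delta$ for $\gtrsim Z$ integer tuples with $0<|t_1\cdots t_r|\ll Z$, then $\|q\gamma\|\lesssim\Delta Z^{-j}$.

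Next suppose that
$$\Big|\sum_{lm\in I',\ m\asymp M}a(l)b(m)e(g(lm))\Big|\gtrsim H,\qquad a,b\lesssim1.$$
Then [MS, Propositions 2.1 and 2.2] give:

**(I)** If $a=1$ and $M\ll x/Y$, then $\|q\alpha_j\|\lesssim H^{-j}$ for $1\le j\le k$.

**(II)** If $Y\ll M\ll x/Y$, then $\|q\alpha_k\|\lesssim TH^{-k}$.

### 2.2. A Diophantine lemma

**Lemma 4.** Let $n_0$ be a positive integer and $Z\ge1$, with $Z^2/n_0$ power small. Suppose that $k\le m\ll1$, $t\lesssim Z^{m+1}$, and
$$\Big\|q\Big(\gamma\binom kjn_0^{k-j}-t\lambda_j(n_0)\Big)\Big\|\lesssim (Z/n_0)^j\qquad(1\le j\le m).$$

(a) If $\gamma=0$, then $t\lesssim Z$.

(b) We have $\|q\gamma\|\lesssim Z^{\min(3,k+1)}n_0^{-k}$.

(c) If $Z^3/n_0$ is power small, then $\|q\gamma\|\lesssim Z^2n_0^{-k}$.

*Proof.* Suppose that $t\lesssim Z^{j+1}$ and that the $\gamma$-term vanishes at index $j$. Then $qt\lambda_j(n_0)$ is power small, so its distance to the nearest integer is its absolute value. Hence $t\lesssim Z^j$. Iterating proves (a), and gives $t\lesssim Z^{k+1}$ in general.

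The condition at $j=k$ now gives $\gamma=a/q+Fn_0^{-k}$ with $F\lesssim Z^{k+1}$. Suppose that $F,t\lesssim Z^{j+1}$ for some $2\le j\le k$, and that $Z^{j+1}/n_0^{j-1}$ is power small. The same reasoning gives
$$\binom kiF+\frac{(-1)^it}{2\pi i}\lesssim Z^j$$
for the two indices $i=j-1$ and $i=j$. These two linear forms are independent, so $F,t\lesssim Z^j$. This step is always available for $j\ge3$, and it is available for $j=2$ in case (c). ∎

### 2.3. Dirichlet polynomials

Let $q,U\ge1$ and $qU\le Q\le x$. Give $\mathcal X=\{\chi\bmod q\}\times[t_0-U,t_0+U]$ the product of counting measure and Lebesgue measure. Let $P_a=\sum_{l\ll L}a(l)\chi(l)l^{-it}$. For measurable $\mathcal S\subset\mathcal X$, the mean value theorem and the Halász–Montgomery inequality [Mo, Chapters 6–8] give
$$\int_{\mathcal S}|P_a|^2\ll\mathcal L^{O(1)}\big(L+\min(Q,|\mathcal S|Q^{1/2})\big)\|a\|_2^2.\tag{2.1}$$
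This integral form follows from the discrete form by averaging over translates of $\mathbb Z$.

The next lemma is a standard type of argument; compare [HI].

**Lemma 5.** Let $P_a,P_b$ have lengths $L,M\ll Q$. For any bounded measurable function $R$ on $\mathcal X$,
$$\int_{\mathcal X}|P_aP_bR|\ll\mathcal L^{O(1)}\|a\|_2\|b\|_2\big((LM)^{1/2}\|R\|_\infty+Q^{7/8}\|R\|_4\big).$$

*Proof.* The set $\mathcal S=\{v<|R|\le2v\}$ has measure at most $\|R\|_4^4v^{-4}$. For $0\le y\le Q$ we have $(L+y)(M+y)\ll LM+Qy$. By Cauchy–Schwarz and (2.1), $\mathcal S$ contributes at most $\mathcal L^{O(1)}\|a\|_2\|b\|_2$ times
$$v(LM)^{1/2}+\min\big(vQ,\ Q^{3/4}\|R\|_4^2/v\big).$$
Sum this over dyadic $v\le\|R\|_\infty$. ∎

### 2.4. Decomposition

We use Heath-Brown's identity [HB], its analogue for $\mu$, and a smooth partition of unity. On $[x/2,2x]$, these express $f\in\{\Lambda,\mu\}$ as a linear combination of $\mathcal L^{O(1)}$ *pieces*
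$$F=a_1*\dots*a_J,\qquad J\le20,$$
with coefficients $O(\mathcal L)$. Here $a_j$ is supported on $n\asymp N_j$, with $N_j\ge1$ and $\prod N_j\asymp x$.

Each $a_j(n)$ equals either $w_j(n/N_j)$, in which case we call it *smooth*, or $\mu(n)1_{n\le(2x)^{1/10}}w_j(n/N_j)$. The functions $w_j$ are smooth, with all derivatives $O(1)$.

**Lemma 6.** After relabelling its factors, every piece has one of the following types.

- **Type I:** $N_1\gg x/Y$.
- **Type II:** some subproduct $M$ of the $N_j$ satisfies $Y\ll M\ll x/Y$.
- **Type III:** $N_1,N_2,N_3\gg Y^{1/2}$, $\ N_1N_2N_3\gg Y^2$ and $N_1N_2\gg x/Y$.
- **Type IV:** one factor has length $N\ll Y^{1/2}$, and the others form two groups of lengths $L,M\ll Y$.

The distinguished factors in types I and III are smooth.

*Proof.* Put $y=\log Y/\log x<3/7$ and $\nu_j=\log N_j/\log\prod_iN_i$, ordered so that $\nu_1\ge\nu_2\ge\cdots$. Suppose the piece is not of type I or II. Then every set of indices is either *small*, with sum less than $y$, or *large*, with sum greater than $1-y$. Singletons are small, and taking complements exchanges small and large sets.

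Let $j\ge2$ be minimal with $\{1,\dots,j\}$ large. Then $\{1,\dots,j-1\}$ and $\{j+1,\dots,J\}$ are small. If $\nu_j\le y/2$, we have type IV. Otherwise $j=2$.

In that case let $i\ge3$ be maximal with $\{1\}\cup\{i,\dots,J\}$ large. Then $\{2,\dots,i-1\}$ and $\{1\}\cup\{i+1,\dots,J\}$ are small. If $\nu_i\le y/2$, we again have type IV. Otherwise $i=3$ and $\{2,3\}$ is large. Then $\nu_1+\nu_2+\nu_3>\frac32(1-y)>2y$, and we have type III.

The last assertion holds because $Y^{1/2}\ge x^{1/6}$. ∎

## 3. Lattice lines near a product hypersurface

Let $d\in\{2,3\}$ and $X\asymp N_1\cdots N_d$. Suppose that
$$K/T\le\sigma\le T^{-1/2},\qquad \sigma N_i\ge K^3,\qquad V:=X\sigma^{d-1}/T\ge K^7.\tag{3.1}$$
Consider real points $\xi$ with $\xi_1\cdots\xi_d=X$ and $\xi_i\asymp N_i$, with the measure $\prod_{i<d}d\xi_i/\xi_i$. Given $X\le X'\le X(1+1/T)$, put
$$\Omega_\xi=\{n\in\mathbb Z^d:\ X<n_1\cdots n_d\le X',\ \ \xi_i\le n_i<e^\sigma\xi_i\ \ (i<d)\},$$
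$$\Gamma_\xi u=\Big(\frac{u_1}{\sigma\xi_1},\dots,\frac{u_{d-1}}{\sigma\xi_{d-1}},\ T\sum_{i\le d}\frac{u_i}{\xi_i}\Big).$$

Let $1\ge\delta\gtrsim1$. Put $\kappa=c_0\delta/K$ and $s=\kappa\sigma$, where $c_0$ is a small constant. Call $u\in\mathbb Z^d$ *admissible* for $\xi$ if $\kappa^{-1}\Gamma_\xi u$ lies in
$$[1,2]\times[0,1]\quad(d=2),\qquad [1,2]\times[4,5]\times[0,1]\quad(d=3).$$
For admissible $u$ and $n\in\Omega_\xi$ we have
$$|u_i|\asymp sN_i,\qquad n_i=\xi_i(1+O(\sigma)),\qquad \sum_iu_i/n_i\ll\kappa/T.\tag{3.2}$$

**Lemma 7.** Let $G:\mathbb Z^d\to\mathbb C$ be $O(1)$ and supported on $n_i\asymp N_i$. Suppose that
$$\Big|\sum_{X<n_1\cdots n_d\le X'}G(n)\Big|\ge\delta X/T.$$
Then for a set of $\xi$ of measure $\gg\delta$, there are $\asymp V\kappa^d$ admissible vectors $u$. For each of them there are $\gg\delta V$ points $n\in\Omega_\xi$ with
$$\Big|\sum_{t=1}^KG(n+tu)\Big|\gg\delta K.$$

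*Proof.* The lattice $\Gamma_\xi\mathbb Z^d$ has covolume $1/V$. Its dual consists of the vectors
$$\big(\sigma(h_1\xi_1-h_d\xi_d),\dots,\sigma(h_{d-1}\xi_{d-1}-h_d\xi_d),\ h_d\xi_d/T\big),\qquad h\in\mathbb Z^d.$$
Let $\nu(\xi)$ count the nonzero dual vectors of sup norm at most $K^2$.

For such a vector, (3.1) forces $0<|h_d|\ll K^2T/N_d$ and
$$h_i\xi_i=h_d\xi_d(1+O(\omega)),\qquad \omega=\frac{K^2}{\sigma|h_d|N_d}\le\frac1K.$$
Given $h_d$, there are $O(|h_d|N_d/N_i)$ choices of the nonzero integer $h_i$. Given $h$, the relevant $\xi$ have measure $O(\omega^{d-1})$. Hence
$$\int\nu(\xi)\,d\xi\ll K^{2d}/V\le1/K.$$

By Poisson summation with a band-limited majorant, a ball of radius $O(1)$ contains $O(V(1+\nu(\xi)))$ lattice points. If $\nu(\xi)=0$, Mahler's transference theorem shows that the covering radius is $O(K^{-2})$. In that case every cube of side $r\ge\kappa$ contains $\asymp Vr^d$ lattice points. This counts the admissible vectors.

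Use the coordinates $z=\Gamma_\xi(n-\xi)$, and write $n_1\cdots n_d=X(1+y/T)$. Then
$$z_d=T\Big(\sigma\sum_{i<d}z_i+\prod_{i<d}(1+\sigma z_i)^{-1}-1\Big)+y\prod_{i<d}(1+\sigma z_i)^{-1}.$$
Since $T\sigma^2\le1$, the region defining $\Omega_\xi$ lies over a bounded box, between two bounded graphs of bounded gradient.

Put $S(\xi)=\sum_{n\in\Omega_\xi}G(n)$. The sum in the hypothesis equals $\sigma^{1-d}\int S(\xi)\,d\xi$, so $\int|S|\ge\delta V$. The points with $\nu(\xi)\ge1$ contribute $O(V/K)$. So on a set of measure $\gg\delta$ we have $\nu(\xi)=0$ and $|S(\xi)|\gg\delta V$.

For such $\xi$, shifting $n$ by $tu$ with $t\le K$ affects only points within $O(K\kappa)$ of the boundary. There are $O(VK\kappa)=O(c_0\delta V)$ of these. Averaging over $t$ gives
$$\sum_{n\in\Omega_\xi}\Big|\sum_{t\le K}G(n+tu)\Big|\gg\delta VK.$$
The lemma follows because $|\Omega_\xi|\ll V$. ∎

## 4. Three smooth variables

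**Proposition 8.** Let $F$ have type I or III, and suppose $|\sum_{n\in I'}F(n)e(g(n))|\gtrsim H$. Then $\|q\alpha_j\|\lesssim H^{-j}$ for $1\le j\le k$.

*Proof.* For type I, note that $w_1(l/N_1)=w_1(x/(mN_1))+O(1/T)$ when $lm\in I$, and apply (I).

For type III, let $r$ be the product of the variables other than $n_1,n_2,n_3$. For a proportion $\gtrsim1$ of the $r$, Lemma 7 applies with $d=3$, $X=x/r$, $\sigma=T^{-1/2}$ and a common $\delta\gtrsim1$. The type III inequalities give (3.1).

We obtain a set of triples $(r,u,\xi)$ of total measure $\gtrsim\sigma xs^3$. Choose one point $n$ for each triple. The smooth weights vary by $O(\sigma)$ along the line through $n$. Write
$$r\prod_{i=1}^3(n_i+tu_i)=x+p_0+p_1t+p_2t^2+p_3t^3=x+p(t).$$
The $p_i$ are integers. By (3.2),
$$p_i\ll H\kappa^i\quad(i\le2),\qquad |p_3|=|ru_1u_2u_3|\asymp xs^3=H\sigma\kappa^3.$$
By (W), after pigeonholing $q$, the coefficients of $g(x+p(t))$ satisfy
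$$\big\|q\,[t^m]\,g(x+p(t))\big\|\lesssim\kappa^m\qquad(m\ge1).\tag{4.1}$$

*Distribution of $p_2$.* Put $y=p_2/(H\kappa^2)\ll1$. Fix $(r,u)$, put $\zeta_i=u_i/(s\xi_i)$, and let $e_1,e_2,e_3$ be the elementary symmetric functions of the $\zeta_i$. Then $e_3$ is fixed, $e_1\ll\sigma$, and $e_2=y+O(\sigma)$.

The $\zeta_i$ lie in the disjoint intervals $[1,2]$, $[4,5]$ and $[-8,-4]$, so they are Lipschitz functions of $(e_1,e_2,e_3)$. Confining $y$ to an interval of length $\sigma$ therefore confines $\xi$ to a set of measure $O(\sigma^2)$. In particular, each pair $(r,u)$ accounts for measure $O(\sigma)$.

There are $O(xs^3)$ pairs in all. Hence there are $\gtrsim xs^3$ pairs for which $y$ visits $\gtrsim1/\sigma$ of the intervals $[i\sigma,(i+1)\sigma)$. Call these pairs *rich*.

*Induction on the coefficients.* We prove by downward induction on $m$ that
$$\|q\alpha_j\|\lesssim H^{-j}\sigma^{-\max(m-2j,0)}\qquad(m/3\le j\le k).\tag{4.2}$$
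This is vacuous for $m=3k+1$, and the case $m=2$ is the proposition.

Assume (4.2) for $m+1$. For $j>m/3$, write $\alpha_j=a_j/q+\beta_j$ with
$$\beta_j\lesssim H^{-j}\sigma^{-\max(m+1-2j,0)}.$$
A monomial $p_0^{i_0}p_1^{i_1}p_2^{i_2}p_3^{i_3}$ occurring in $[t^m]p(t)^j$ has size $O(H^j\sigma^{i_3}\kappa^m)$, and $i_3=m-2j+i_1+2i_0$. Its product with $\beta_j$ is therefore $\lesssim\kappa^m$, unless $i_0=i_1=0$. So (4.1) becomes
$$\Big\|q\Big(1_{3\mid m}\,\alpha_{m/3}\,p_3^{m/3}+\sum_{m/3<j\le\min(k,m/2)}c_jy^{3j-m}\Big)\Big\|\lesssim\kappa^m,\tag{4.3}$$
where
$$c_j=\binom j{m-2j}\beta_jp_3^{m-2j}(H\kappa^2)^{3j-m},\qquad |c_j|\asymp|\beta_j|H^j\sigma^{m-2j}\kappa^m\lesssim\kappa^m/\sigma.$$

Fix a rich pair. By the bound on $c_j$, (4.3) remains true when $y$ is rounded to a multiple $i\sigma$. Applying (V) in the variable $i$ gives
$$\|qc_j\sigma^{3j-m}\|\lesssim\kappa^m\sigma^{3j-m}.$$
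The number $qc_j\sigma^{3j-m}$ is itself power small, so $c_j\lesssim\kappa^m$. This proves (4.2) for $m/3<j\le m/2$. For $j>m/2$ there is nothing new to prove.

The sum over $j$ can now be deleted from (4.3) for every rich pair. If $3\mid m$, then (V′) gives
$$\|q\alpha_{m/3}\|\lesssim\kappa^m(xs^3)^{-m/3}=(H\sigma)^{-m/3}.$$
This completes the induction. ∎

## 5. A trilinear estimate with arbitrary coefficients

**Proposition 9.** Let $LMN\asymp x$, with $L,M\ll Y$ and $N\ll Y^{1/2}$. Let $a,b,c$ be bounded by $1$ and supported on $l\asymp L$, $m\asymp M$ and $n\asymp N$ respectively. If
$$\Big|\sum_{lmn\in I'}a(l)b(m)c(n)e(g(lmn))\Big|\gtrsim H,$$
then $\|q\alpha_k\|\lesssim TH^{-k}$.

*Proof.* Put $D=T^2/(LM)\asymp T^2N/x$ and $Z_0=Dx^{3\eta}$. Then
$$x^\eta\ll Z_0\ll T^{5/2}x^{4\eta-1}\ll x^{1/19},\qquad N/Z_0\gg x^{3/19}.\tag{5.1}$$
We work at scales $Z\in[Z_0,T^{1/2}]$, with $\sigma=Z/T$.

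**Step 1: differencing.** For $\gtrsim N$ values of $n$, Lemma 7 applies to
$$G(l,m)=a(l)b(m)e(g(lmn)),$$
with $d=2$, $X=x/n$ and a common $\delta\gtrsim1$. Indeed $V\asymp Z/D\ge x^{3\eta}$ and $\sigma L,\sigma M\gg x^{2\eta}$. Write the admissible vectors as $(u,-v)$, and put
$$E=\kappa^2H/D\asymp\kappa^2L^2M^2N/T^3 .$$

A point $(l,m)$ lies in $\Omega_\xi$ for a set of $\xi$ of measure at most $\sigma$. So there are $\gtrsim NV^2\kappa^2/\sigma\asymp ZE$ quintuples $(l,m,n,u,v)$ with
$$lmn\in I,\qquad \frac ul\asymp s,\qquad \frac ul-\frac vm\ll \frac sZ,\qquad\Big|\sum_{t\le K}G(l+tu,m-tv)\Big|\gtrsim K.$$
By pigeonholing, for some $s_0\asymp s$ there are $\gtrsim E$ such quintuples in which both $u/l$ and $v/m$ lie in $\mathcal J=[s_0,s_0(1+C/Z)]$.

Fix a smooth $\psi\ge0$, supported in $[-1,2]$ and equal to $1$ on $[0,1]$. Define
$$W(\gamma)=\sup_{|a^*|,|b^*|\le1}\Big|\sum_{\substack{l\asymp L\\ u/l\in\mathcal J}}\ \sum_{\substack{m\asymp M\\ v/m\in\mathcal J}}a^*(l,u)b^*(m,v)\sum_{n\ge1}\psi\Big(T\log\frac{lmn}x\Big)e\big(\gamma(uvn)^k\big)\Big|.$$

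Let $\phi$ be a bounded function supported on $[1,K]$, and put $\partial_h\phi(t)=\phi(t+h)\overline{\phi(t)}$. The sum
$$\sum_{t,h_1,\dots,h_{2k}}\partial_{h_1}\cdots\partial_{h_{2k}}\phi(t)$$
is nonnegative. By repeated Cauchy–Schwarz it is $\gtrsim K^{2k+1}$ whenever $|\sum\phi|\gtrsim K$.

Apply this to $\phi(t)=G(l+tu,m-tv)1_{[1,K]}(t)$. Sum over all quintuples occurring in $W$, with the weight $\psi$. The differenced phase is $\gamma_h(uvn)^k$, where
$$\gamma_h=(-1)^k(2k)!\,h_1\cdots h_{2k}\,\alpha_k.$$
For fixed $t$ and $h$, the differenced coefficients depend only on $(l,u)$ and on $(m,v)$. Hence
$$\sum_{|h_i|\le K}W(\gamma_h)\gtrsim EK^{2k}.\tag{5.2}$$

**Step 2: small $\gamma$.** Put $\Phi=\gamma(xs_0^2)^k/Z^2$. We claim that
$$W(\gamma)\ll E\big((1+|\Phi|)^{-1/2}+x^{-c}\big)\qquad\text{if }|\Phi|\le x^\eta.\tag{5.3}$$

Define bounded quantities $y_1,y_2,\omega$ by
$$(u/l)^k=s_0^k(1+y_1/Z),\qquad (v/m)^k=s_0^k(1+y_2/Z),\qquad lmn=xe^{\omega/T}.$$
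Then
$$\gamma(uvn)^k=\Phi Z^2e^{k\omega/T}+\Phi Z(y_1+y_2)+\Phi y_1y_2+O(|\Phi|Z/T).$$
The error contributes $O(x^{-c}W(0))$, and it is absent when $\gamma=0$. We may therefore ignore it, proving the case $\gamma=0$ first.

Absorb the second term into $a^*$ and $b^*$. Absorb the first into $\psi_1(\omega)=\psi(\omega)e(\Phi Z^2e^{k\omega/T})$. Since $Z^2\le T$, we have $\psi_1^{(j)}\ll x^{j\eta}$. Mellin inversion gives
$$\sum_n\psi_1\Big(T\log\frac{lmn}x\Big)=\Psi(1)\frac x{lm}+\frac1{2\pi}\int\zeta(\tfrac12+it)\Big(\frac x{lm}\Big)^{1/2+it}\Psi(\tfrac12+it)\,dt,\tag{5.4}$$
where $\Psi(z)=T^{-1}\int\psi_1(\omega)e^{z\omega/T}d\omega\ll1/T$. The range $|t|>Tx^{2\eta}$ is negligible.

Consider the first term of (5.4). There are $O(sL)$ values of $u$, each with $O(L/Z)$ values of $l$. So there are $O(\kappa L^2/T)$ pairs $(l,u)$. Since $L/Z\gg x/Y^2\ge x^{3/19}$, only $O(\kappa L^2/(T(1+|\Phi|)))$ pairs have $y_1$ in a given interval of length $(1+|\Phi|)^{-1}$. The same holds for $(m,v)$.

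The double large sieve [GK, Lemma 7.5] bounds $|\sum a^*b^*e(\Phi y_1y_2)|^2$ by $O((1+|\Phi|)\mathcal N_1\mathcal N_2)$. Here $\mathcal N_i$ counts pairs of indices whose values of $y_i$ differ by at most $(1+|\Phi|)^{-1}$. The first term of (5.4) therefore contributes $O(E(1+|\Phi|)^{-1/2})$.

In the second term, separate the variables in $e(\Phi y_1y_2)$ by Fourier inversion, at a cost $O(x^{2\eta})$. Each $l$ occurs with $O(x^\eta)$ values of $u$. So the resulting Dirichlet polynomial in $l$ has coefficients of $\ell^2$ norm $\ll x^{\eta}LT^{-1/2}$, and similarly for $m$.

Apply Lemma 5 with modulus $1$, $Q=Tx^{2\eta}$ and $R=\zeta(\frac12+it)$. Weyl's bound and the fourth moment give $\|R\|_\infty\ll Q^{1/6+\eta}$ and $\|R\|_4\ll Q^{1/4+\eta}$. The contribution is
$$\ll x^{O(\eta)}\frac{N^{1/2}LM}{T^2}\big((LM)^{1/2}T^{1/6}+T^{9/8}\big)\ll Ex^{O(\eta)}\Big(\frac{T^{7/6}}{x^{1/2}}+\frac{T^{19/8}}x\Big).$$
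The constants in $O(\eta)$ are absolute. Since $T\le x^{8/19-\varepsilon}$, this proves (5.3).

In particular $W(\gamma)\le W(0)\ll E$ for every $\gamma$. So (5.2) implies
$$W(\gamma_h)\gtrsim E\quad\text{for }\gtrsim K^{2k}\text{ tuples }h\text{ with }K\lesssim|h_i|\le K.\tag{5.5}$$

**Step 3: the smallest scale.** Take $Z=Z_0$, and suppose $W(\gamma)\gtrsim E$. There are $O(s^2LM)=O(EZ^2/H)$ pairs $(u,v)$. For a fixed pair, $l$ and $m$ lie in intervals of lengths $O(L/Z)$ and $O(M/Z)$, and $n$ lies in an interval $J$ of length $O(N/Z)$. Put
$$R(t)=\sum_{n\in J}e\big(\gamma(uv)^kn^k\big)n^{-it}.$$

Separate the variables in $\psi$ by Fourier inversion; the range $|t|>Y$ is negligible. On $|t|\le Y$, (2.1) applied to $R^2$ gives $\|R\|_4^4\lesssim Y(N/Z)^2$. By Lemma 5, the pair $(u,v)$ contributes
$$\lesssim\frac H{Z^2}\Big(\frac{\|R\|_\infty}{N/Z}+\Big(\frac{Y^{9/4}Z}x\Big)^{1/2}\Big).$$
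By (5.1), $Y^{9/4}Z/x\ll x^{O(\eta)}T^{19/4}/x^2$, which is power small. Hence $\|R\|_\infty\gtrsim N/Z$ for $\gtrsim s^2LM$ pairs.

For such a pair, expand $t\log n$ about an integer $n_0\in J$. Take a bounded order, at least $k$, large enough to make the error power small. Apply (W), and then Lemma 4(c), whose hypothesis holds by (5.1). This gives
$$\|q\gamma(uv)^k\|\lesssim Z^2N^{-k}.$$
Now (V′) gives $\|q\gamma\|\lesssim Z^2(xs^2)^{-k}$. This bound is at most $T^2/(x\kappa^2)$, so it is power small.

Apply this to each $\gamma_h$ in (5.5), and use (V′) in the variables $h_i$. Since $sK\gtrsim\sigma$, we obtain
$$\|q\alpha_k\|\lesssim\Theta(Z_0),\qquad\text{where }\ \Theta(Z)=Z^2(xZ^2/T^2)^{-k}.$$

**Step 4: increasing the scale.** Write $\alpha_k=a_0/q+\beta$ with $\beta\lesssim\Theta(Z_0)$. Split $l,m,n$ into residue classes modulo $q$. This lets us replace $g(n)$ by $g(n)-a_0n^k/q$, so we may assume $\alpha_k=\beta$.

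Suppose that $\beta\lesssim\Theta(Z')$ for some $Z'\ge Z_0$, and let
$$Z'\le Z\le\min(Z'x^{\eta/(4k)},T^{1/2}).$$
Take a tuple $h$ from (5.5) at scale $Z$. The value of $\Phi$ belonging to $\gamma_h$ satisfies
$$|\beta|/\Theta(Z)\lesssim|\Phi|\ll|\beta|/\Theta(Z)\lesssim x^{\eta/2}.$$
So (5.3) applies, and it forces $\Phi\lesssim1$. Thus $\beta\lesssim\Theta(Z)$.

After $O(k/\eta)$ steps we reach $Z=T^{1/2}$, where $\Theta(Z)=TH^{-k}$. ∎

### Proof of Theorem 2

Some piece $F$ satisfies $|S_F(g)|\gtrsim H$. For types I and III, Proposition 8 gives (1.1) with $t=0$.

For types II and IV we prove (1.1) by induction on $k$, allowing arbitrary coefficients $\lesssim1$ and any interval $I'$. The case $k=0$ is vacuous. By (II) or Proposition 9, we can write
$$\alpha_k=a/q+t\lambda_k(x),\qquad t\lesssim T^{k+1}.$$
Then, for $0\le h\le H$,
$$g(x+h)=\frac t{2\pi}\log\frac{x+h}x+\frac{ah^k}q+g_1(x+h)+R(h).$$
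Here $g_1$ has degree less than $k$ and coefficients $\alpha_j-t\lambda_j(x)$ for $1\le j<k$, and $R'\lesssim1/H$.

Remove $e(R)$ by partial summation, absorb $n^{it}$ into the coefficients, and split the variables into classes modulo $q$. The induction hypothesis applies to $g_1$ and supplies some $t'\lesssim T^k$. Since $t'\lambda_k(x)\lesssim H^{-k}$, (1.1) holds with $t+t'$.

The assertion about monomials follows from Lemma 4(b), with $n_0=x$ and $Z=T$. ∎

## 6. Mean values at arbitrary height

In this section $U=Tx^{\eta/2}$ and $|t_0|\le x^{O(1)}$. For a piece $F$, put
$$P_j(\chi,t)=\sum_n a_j(n)\chi(n)n^{-1-it},\qquad P=\prod_jP_j.$$
Each $P_j$ is $O(1)$.

**Lemma 10.** Let $\chi$ have modulus at most $\mathcal L^{B}$, and let $P_1$ be a smooth factor of length $N\ge x^{0.22}$. Let $R(t)=\sum_{m\asymp M}b(m)m^{-1-it}$, where $|b(m)|\le x^{o(1)}$ and $Y\ll NM\ll x$. If $|t_0|\ge Y$, then
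$$\int_{|t-t_0|\le U}|P_1R|^2\,dt$$
is power small.

*Proof.* Put $V=N^2/U\ge x^{0.01}$. Insert a nonnegative majorant whose Fourier transform $\psi$ is smooth and compactly supported, and expand the square. The integral is
$$\ll \frac{x^{o(1)}}{M^2V}\sum_{m,m'\asymp M}|S(m,m')|,$$
where, with $w(y)=w_1(y)/y$,
$$S(m,m')=\sum_{n,n'}\chi(n)\bar\chi(n')\,w\Big(\frac nN\Big)\bar w\Big(\frac{n'}N\Big)\,\psi\Big(U\log\frac{nm}{n'm'}\Big)\Big(\frac n{n'}\Big)^{-it_0}.$$
We must show that $\sum|S(m,m')|\ll M^2Vx^{-c}$.

For fixed $m,m'$, the map
$$(n,n')\mapsto\Big(\frac{n'}N,\ \frac{U(nm-n'm')}{NM}\Big)$$
sends $\mathbb Z^2$ to a lattice of covolume $\asymp1/V$. It sends the support of the sum into a bounded set.

We choose a primitive vector $(u,u')\in\mathbb Z^2$ whose image has length $\ell\ll V^{-1/6}$, as follows.

1. If the shortest nonzero lattice vector has length at most $V^{-2/3}$, take that vector.
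2. Otherwise the covering radius is $O(V^{-1/3})$, by Minkowski's second theorem. Choose a lattice vector within that distance of $(V^{-1/6},0)$, and take the primitive vector in its direction.

Split the sum into lines $un'-u'n=h$. Comparing determinants gives $h\ll V\ell$. Each line contains $O(1/\ell)$ points of the support.

*The line $h=0$.* On it, $d=\gcd(n,n')\gg1/\ell\gg V^{1/6}$. By the divisor bound, the total number of such quadruples $(m,m',n,n')$ is
$$\ll x^{o(1)}\sum_{V^{1/6}\ll d\ll N}\frac{NM}d\Big(1+\frac{NM}{dU}\Big)\ll x^{o(1)}M^2V\big(x^{-\eta/2}+V^{-1/6}\big).$$

*Case 1 with $um\ne u'm'$.* Here $uu'\ne0$, since otherwise $\ell\gg U/N$, which is much larger than $V^{-2/3}$. Also
$$0<|u'|\ll NV^{-2/3},\qquad 0<|um-u'm'|\ll NMV^{-2/3}/U.$$
Choose $u'$, $m'$ and the difference $um-u'm'$, and then use the divisor bound. This shows that at most $x^{o(1)}M^2V^{-1/3}$ pairs $(m,m')$ arise. For each pair, the lines with $h\ne0$ contain $O(V)$ points. This is acceptable.

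*The remaining cases.* Now $|u'|/N\asymp\ell$. The lines with $0<|h|\le V\ell x^{-\eta/4}$ contain $O(Vx^{-\eta/4})$ points. On any other line, consider the phase
$$\phi(y)=t_0\log\frac{n+yu}{n'+yu'}.$$
Put $a=u/(n+yu)$ and $a'=u'/(n'+yu')$. Then $|a'|\asymp\ell$ and $|a-a'|\asymp|h|/N^2\ll\ell/U$. For every fixed $j\ge1$,
$$|\phi^{(j)}(y)|=(j-1)!\,|t_0|\,|a^j-a'^j|\asymp G\ell^j,\qquad G=\frac{|t_0h|}{N^2\ell}\in[x^{\eta/4},x^{O(1)}].$$

Van der Corput's estimate [GK, Theorem 2.9] bounds the sum of $\exp(-i\phi)$ over any subinterval by
$$\ll\ell^{-1}\big((G\ell^j)^{1/(2^j-2)}+G^{-1}\big)\qquad(j\ge3).$$
For large fixed $j$ this is $O(\ell^{-1}x^{-c})$. The characters are removed by splitting $y$ into residue classes, at a logarithmic cost. The weights have bounded variation on each line. Summing over the $O(V\ell)$ lines completes the proof. ∎

**Proposition 11.** Suppose that $|t_0|\le Y$, or that $F$ has type II or IV.

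(a) If $q\le x^{\eta/2}$, then
$$\sum_{\chi\bmod q}\int_{|t-t_0|\le U}|P|\,dt\ll\mathcal L^{O(1)}.$$

(b) Given $A$ and $B$, there is $A'$ such that, for $q\le\mathcal L^B$, the part of this expression with $|t|\ge\mathcal L^{A'}$ is $O(\mathcal L^{-A})$.

*Proof.* In (b) we use the standard pointwise bound
$$P_j\ll\mathcal L^{-A_1}\qquad(N_j\gg x^{1/20},\quad \mathcal L^{A'}\le|t|\le x^{O(1)}).\tag{6.1}$$
It holds for any $A_1$ once $A'$ is large. It follows from van der Corput's estimates, the Vinogradov–Korobov zero-free region and Siegel's theorem; compare [MSTT, Lemma 3.9].

For a smooth factor, shift its Mellin integral to the critical line. This writes $P_j$ as $P_j'$ plus a residue of size $O(1_{\chi=\chi_0}(1+|t|)^{-2})$. The residue contributes acceptably to both (a) and (b). The fourth moment of Dirichlet $L$-functions [Mo, Chapter 10] gives
$$\sum_\chi\int_{|t|\le2Y}|P_j'|^4dt\ll x^{o(1)}qY/N_j^2.\tag{6.2}$$

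*Type I.* Here $q(1+|t|)\le N_1x^{-c}$, so $P_1'$ is negligible by Poisson summation.

*Type III.* Apply Hölder's inequality, with (6.2) for $P_1'$ and $P_2'$, and (2.1) for the product of the other factors. The resulting bound is
$$x^{o(1)}\Big(\frac{qY}{N_1N_2}\Big)^{1/2}\Big(1+\frac{YN_1N_2}x\Big)^{1/2}\ll x^{o(1)}\Big(\frac{qY^2}x\Big)^{1/2},$$
which is power small.

*Type IV.* Let $P_j$ be the factor of length $N$, and note that $N\gg x/Y^2\ge x^{3/19}$. By (2.1), $\|P_j\|_4^4\ll\mathcal L^{O(1)}Y/N^2$. Apply Lemma 5 with $Q=Y$, taking $R$ to be $P_j$ restricted to the range of integration. This gives the bound
$$\mathcal L^{O(1)}\big(\|R\|_\infty+Y^{9/8}x^{-1/2}\big).$$
The second term is power small. Part (a) follows, and so does (b), by (6.1).

*Type II.* Part (a) follows from Cauchy–Schwarz and (2.1). For (b), we treat each character separately.

First suppose that some factor, say $P_1$, has length $N>x^{0.22}$. Write $P=(P_1R)R'$, where $P_1R$ and $R'$ both have length $\gg Y$, and let $M$ be the length of $R$. By Cauchy–Schwarz and (2.1), it suffices to save a power in the mean square of $P_1R$, or of $P_1'R$. If $|t_0|>Y$, Lemma 10 does this. If $|t_0|\le Y$, then (6.2) and (2.1) give
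$$\int|P_1'R|^2\ll x^{o(1)}\Big(\frac Y{N^2}\Big(1+\frac U{M^2}\Big)\Big)^{1/2},$$
which is power small.

Now suppose that every $N_j\le x^{0.22}$. Group the factors into polynomials with lengths in $[x^{0.01},x^{0.23}]$. Split the range of integration into sets on which $|P|\asymp x^{-\lambda}$. The range $\lambda\ge1/2$ is trivial.

At each point of such a set, some group, of length $x^\nu$, has size $\gg x^{-\nu\lambda}$. A bounded power of that group has length $x^p$ with $0.33\le p\le0.495$, and size $\gg x^{-p\lambda}$. Let $\mathcal S$ be the set belonging to a given $\lambda$ and a given group.

If $\lambda\le0.1$, then $x^{p(1-2\lambda)}\ge x^{0.264}$, which exceeds $Y^{1/2}$ by a power of $x$. So (2.1) gives $|\mathcal S|\ll\mathcal L^{O(1)}x^{2p\lambda}$. The contribution of $\mathcal S$ is $\ll\mathcal L^{O(1)}x^{-\lambda/100}$, which is acceptable by (6.1).

For $\lambda\ge0.1$ we also use the theorem of Guth and Maynard [GM, Theorem 1.1]. It concerns a polynomial $\sum_{n\sim N}b_nn^{it}$ with $|b_n|\le1$. The number of one-separated points of $[0,U]$ at which it has size at least $v$ is
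$$\ll U^{o(1)}(N^2v^{-2}+N^{18/5}v^{-4}+UN^{12/5}v^{-4}).$$
Combining this with (2.1), and using $Y\le x^{0.422}$, we get
$$|\mathcal S|\ll x^{o(1)}\Big(x^{2p\lambda}+\min\big(x^{0.422+p(2\lambda-1)},\ x^{p(4\lambda-0.4)}+x^{0.422+p(4\lambda-1.6)}\big)\Big).$$
We have $2p\lambda\le\lambda-0.001$. For the minimum there are two cases.

- Suppose $\lambda\ge0.28$, or $\lambda\ge0.2$ and $p\ge0.38$. Then $p+\lambda(1-2p)\ge0.425$, so the first entry is at most $x^{\lambda-0.003}$.
- Otherwise $p(4\lambda-0.4)\le\lambda-0.002$, and $0.422+p(4\lambda-1.6)\le1.32\lambda-0.106\le\lambda-0.01$.

In both cases $x^{-\lambda}|\mathcal S|$ is power small. ∎

## 7. Proof of Theorem 1

Suppose that $|S_f(g)|>H\mathcal L^{-A}$, and apply Theorem 2 with a small fixed $\rho$. After changing $t$ by an amount $\lesssim T$, we may write
$$\alpha_j=a_j/q+t_0\lambda_j(x)+\phi_jH^{-j}\qquad(1\le j\le k),$$
where
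$$\phi_1=0,\qquad q,\phi_j\lesssim1,\qquad t_0\lesssim T^{k+1},\qquad (q,a_1,\dots,a_k)=1.$$
Put $\phi_{k+1}=-t_0\lambda_{k+1}(x)H^{k+1}$, and set
$$\phi(z)=\sum_j\phi_jz^j,\qquad \Phi=1+\max_j|\phi_j|\lesssim1,\qquad r(n)=\sum_j a_j(n-x)^j.$$

Let $\psi$ be a smooth cutoff of bounded variation, supported on $[0,1]$. Take it equal to $1$ except within $\mathcal L^{-A-2}$ of the endpoints. Put
$$\Omega(y)=\psi\Big(\frac{y-x}H\Big)\,e\Big(\phi\Big(\frac{y-x}H\Big)\Big)\,y^{it_0}.$$
By Taylor's theorem, the sum $S=\sum_nf(n)e(r(n)/q)\Omega(n)$ satisfies $|S|\gg H\mathcal L^{-A}$.

Define
$$S_d=\sum_{(n,q)=1}f(n)e(r(dn)/q)\Omega(dn).$$
For $f=\Lambda$ we have $S=S_1+O(\mathcal L^2)$. For $f=\mu$ we have $S=\sum_{d\mid q}\mu(d)S_d$.

Each $S_d$ has the same form as $S_1$, with $x,H$ replaced by $x/d,H/d$. Rounding $x/d$ and halving $\varepsilon$ are harmless. The least common denominator $q_d$ of the nonconstant coefficients of $r(dn)/q$ is at least $q/d^k$. We write the estimates for $d=1$; they apply in the same way to every $d$.

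**Bounding $q$ and $\Phi$.** Decompose $f$ into pieces. If $|t_0|>Y$, we claim that each piece of type I or III contributes at most $Hx^{-\rho}/(q\Phi)$.

If not, its contribution is $\gtrsim H$. Remove $\psi$ by partial summation, detect $(n,q)=1$ by additive characters, and expand $t_0\log n$ to degree $k+1$. Proposition 8 then gives $\|q't_0\lambda_j(x)\|\lesssim H^{-j}$ for $j\le k+1$, with some $q'\lesssim1$. Lemma 4(a) gives $t_0\lesssim T$, a contradiction.

For the remaining pieces, expand $1_{(n,q)=1}e(r(n)/q)$ in Dirichlet characters. If $r$ is nonconstant as a polynomial modulo $p$, then by [CZ, Co]
$$\sum_{n\bmod p^a}\chi(n)e(r(n)/p^a)\ll_kp^{a(1-1/(k+1))}.$$
By the Chinese remainder theorem, each coefficient in the expansion is $O(q^{-1/(k+2)})$. For $S_d$, the function factors through $(\mathbb Z/q_d\mathbb Z)^*$, and the bound is $O(q_d^{-1/(k+2)})$.

Put $\widetilde\Omega(t)=\int\Omega(y)y^{it}dy$. Mellin inversion gives
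$$\sum_nF(n)\chi(n)\Omega(n)=\frac1{2\pi}\int\widetilde\Omega(t)P(\chi,t)\,dt.\tag{7.1}$$
The range $|t+t_0|>U$ is negligible, by integration by parts. In the remaining range, $(t+t_0)\log(1+z/T)$ is linear in $z\in[0,1]$ up to a power small error. Since $\phi$ has no linear term, van der Corput's bound for integrals with polynomial phase gives $\widetilde\Omega(t)\ll H\Phi^{-1/(k+1)}$.

Proposition 11(a) now yields
$$S_d\ll (H/d)\,\mathcal L^{O(1)}(q_d\Phi)^{-1/(k+2)}.$$
Summing over $d$ gives $S\ll H\mathcal L^{O(1)}(q\Phi)^{-1/(2k+4)}$. Hence $q,\Phi\le\mathcal L^{B_1}$ for some $B_1=B_1(A,k,\varepsilon)$.

**Bounding $t_0$.** Let $A_1$ be large. If $|t_0|>Y$, then (7.1) and Proposition 11(b) give $S_1\ll H\mathcal L^{-A_1}$.

If $|t_0|\le Y$, we claim that
$$\sum_nf(n)\chi(n)\Omega(n)=1_{f=\Lambda,\ \chi=\chi_0}\int\Omega(y)\,dy+O(H\mathcal L^{-A_1}).\tag{7.2}$$
Let $\omega$ be smooth and compactly supported, and equal to $1$ on $[-1,1]$. By Proposition 11(b), in each piece we may replace $\Omega$ by
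$$\Omega_0(y)=\frac1{2\pi}\int\widetilde\Omega(t)\,\omega(t\mathcal L^{-A'})\,y^{-1-it}dt.$$
This is a multiplicative convolution of $\Omega$ with a Schwartz kernel of width $\mathcal L^{-A'}$. Its contribution outside $[x/2,2x]$ is therefore $O(H\mathcal L^{-A_1})$. On $[x/2,2x]$, its size and total variation are $\ll(H/x)\mathcal L^{2A'}$. Also $\int\Omega_0=\int\Omega$. Reassembling the pieces and applying the Siegel–Walfisz theorem proves (7.2).

For $f=\mu$, these estimates contradict $|S|\gg H\mathcal L^{-A}$.

For $f=\Lambda$, they force $|\int\Omega|\ge H\mathcal L^{-O(1)}$. Integration by parts gives $\int\Omega\ll H\Phi T/|t_0|$, so $|t_0|\le T\mathcal L^{O(1)}$. Therefore $\|q\alpha_j\|\le\mathcal L^{O(1)}H^{-j}$ for every $j$, as required.

**Monomials.** This step follows [MS], and it is valid in the whole range of $H$. For $g(n)=\alpha n^k$, replace $q$ by $k!\,q$. Then
$$\|q\alpha x^{k-j}\|\le\mathcal L^{O(1)}H^{-j}\qquad(1\le j\le k).$$
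Suppose that $\|q\alpha\|\le\mathcal L^{O(1)}x^{j-k}H^{-j}$ for some $j\ge2$; this holds for $j=k$. Then $x^{k-j+1}\|q\alpha\|<1/2$, so this number equals $\|q\alpha x^{k-j+1}\|$. The supposition therefore holds for $j-1$. The case $j=1$ is the stated bound. ∎

## 8. Proof of Theorem 3

Let $\mathcal L=\log X$ and $f(\alpha)=\sum_{|p-X|\le H}(\log p)e(\alpha p^k)$. Put $m=k(k+1)/2+1$ if $k\ge2$, and $m=1$ if $k=1$. Then $s>2m$. We first show that
$$\int_0^1|f|^{2m}d\alpha\ll\mathcal L^{2m}H^{2m-1}X^{1-k}.\tag{8.1}$$

For $k=1$ this is Parseval's identity. For $k\ge2$ we follow Daemen [D]. Write the variables of the underlying equation as $X_0+h_i$ with $X_0=\lfloor X\rfloor$, and put $\sigma_j=\sum_{i\le m}(h_i^j-h_{m+i}^j)$. The equation becomes
$$\sum_{j=1}^k\binom kjX_0^{k-j}\sigma_j=0.$$
Given $\sigma_1,\dots,\sigma_{j-1}$ with $j<k$, there are $O(H^{j+1}/X)$ choices of $\sigma_j$. The value of $\sigma_k$ is then determined. So there are $O(H^{k(k+1)/2-1}X^{1-k})$ tuples $(\sigma_j)$.

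Each tuple arises $O(H^{2m-k(k+1)/2})$ times, by Vinogradov's mean value theorem above the critical exponent [BDG]. This proves (8.1).

Let $\mathfrak M$ be the union of the arcs
$$|\alpha-a/q|\le\mathcal L^BX^{1-k}H^{-1},\qquad q\le\mathcal L^B,\quad (a,q)=1.$$
If $B$ is large, Theorem 1 gives $f\ll H\mathcal L^{-A-2m}$ outside $\mathfrak M$. By (8.1), that region contributes $O(H^{s-1}X^{1-k}\mathcal L^{-A})$.

Formula (7.2), with $t_0=0$ and $\phi=0$, gives the Siegel–Walfisz theorem in intervals of length at least $X^{11/19+\varepsilon}$. Partial summation then shows that on $\mathfrak M$, for any $A_1$,
$$f(a/q+\beta)=\frac{S(q,a)}{\varphi(q)}v(\beta)+O(H\mathcal L^{-A_1}),$$
where
$$S(q,a)=\sum_{\substack{r\bmod q\\ (r,q)=1}}e(ar^k/q),\qquad v(\beta)=\int_{X-H}^{X+H}e(\beta y^k)\,dy.$$

We have $v(\beta)\ll H(1+X^{k-1}H|\beta|)^{-1}$. Also $S(q,a)\ll q^{1/2+\varepsilon}$ by [Hua], and $|S(q,a)|\le1$ when $k=1$. The singular series
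$$\mathfrak S(n)=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\ (a,q)=1}}\Big(\frac{S(q,a)}{\varphi(q)}\Big)^se(-an/q)$$
and the singular integral therefore converge absolutely. Their tails are acceptable once $B$ is large. Integrating over $\mathfrak M$ gives the theorem. ∎
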